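\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{Remark}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\X}{\mathfrak X}
\newcommand{\Ent}{\mathcal S}
\newcommand{\bx}{\mathbf x}
\newcommand{\sx}{\mathsf x}
\newcommand{\sq}{\mathsf q}

\title{Bulk limits of lozenge tilings\\ with elliptic and general weights}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Borodin, Gorin and Rains found the local limits of $q$-Racah weighted lozenge tilings of a hexagon and described their slopes by a quadratic equation. We extend this theorem in three directions.

First, we treat the elliptic weights, of which the $q$-Racah weights are a degeneration. We compute the limit shape and the local limit at every interior point of the hexagon.

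Second, we prove convergence to the ergodic Gibbs measures at all liquid points for arbitrary simply connected domains and arbitrary weights, provided that the external field is bounded in $L^s$ for some $s>2$. The statement fails for $s=2$.

Third, for the elliptic and $q$-Racah weights on any simple polygon, we show that the slopes of the local limits are governed by an algebraic curve.
\end{abstract}

\tableofcontents

\section{Introduction}

Uniformly random lozenge tilings of large domains are well understood in the bulk. Three groups of results are relevant here.

(1) The rescaled height function concentrates near a deterministic \emph{limit shape}, see \cite{CKP}.

(2) Near a liquid point the tiling converges to the ergodic Gibbs measure whose slope is the gradient of the limit shape. This was first known for special domains, see, e.g., \cite{Go1}, \cite{P}. Aggarwal \cite{A} proved it for general simply connected ones.

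(3) For polygonal domains the slope is determined by an algebraic curve, see \cite{KO}, \cite{ADPZ}. For the hexagon this curve is a conic. The fluctuations in polygons were recently identified in \cite{H}.

Less is known when the weight of a lozenge depends on its position. Borodin, Gorin and Rains \cite{BGR} introduced a family of elliptic weights. For its $q$-Racah degeneration on the hexagon they proved (2) and found the conic. They left the elliptic case open, and asked whether the curve stays algebraic for other polygons.

For the $q$-Racah weights, limit shapes and Gaussian fluctuations were later obtained in \cite{DK}, \cite{DDL} for hexagons. Gorin and Huang \cite{GH} treated trapezoids and proved algebraicity for this class of polygons. For the elliptic weights, Betea \cite{Be} expressed the correlation kernel through biorthogonal functions and simulated the frozen boundary. As far as we know, neither the limit shape nor the local limits have been computed in the elliptic case.

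In this paper we solve the elliptic model on the hexagon (Theorem \ref{Th_hexagon}). We then prove (2) for weights with no integrable structure, on any simply connected domain (Theorem \ref{Th_general}). Finally, we answer the algebraicity question for all simple polygons, for both $q$-Racah and elliptic weights (Theorem \ref{Th_polygon}). Outside the hexagon we do not determine the curve or its exact degree. We also do not consider the regime of fixed $q$, for which see \cite{KP}.

For the hexagon we use the spectral projection method of \cite{BO}, as was done in \cite{Go1}, \cite{BGR}. The obstacle noted in \cite{BGR} is that the biorthogonal functions are not eigenfunctions of a difference operator. We show that their span is nevertheless the top spectral subspace of a Jacobi matrix. Its eigenvalues are not needed, because the threefold symmetry of the model identifies the spectral threshold.

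The second theorem is reduced to Aggarwal's theorem by a descent through scales, a strategy also used in \cite{A}. Each step combines a quantitative form of the counting argument of \cite{CKP} with a blow-up argument of the kind familiar from partial regularity theory, cf.\ \cite{Ev}.

The third theorem relies on an idea of Okounkov \cite{O}. For the weight $q^{volume}$ he constructed a module of linear growth out of the kernel of the Kasteleyn operator, and announced that it degenerates to the curve of the limit shape; see also \cite{OR}. We construct such a module for our weights and use Theorem \ref{Th_general} to pass to the limit.

\section{Model and results}

\subsection{Combinatorial interpretations}

We use the triangular lattice with vertices $(t,x)\in\Z^2$ and edges parallel to $(1,0)$, $(0,1)$, $(1,1)$. We also use the symmetric coordinates
$$x_1=x,\qquad x_2=t-x,\qquad x_3=-t,$$
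with indices taken modulo $3$. A unit triangle lies in three strips $|x_k-n_k|\le\frac12$, and we label it by $n\in(\Z+\frac12)^3$. For such triples we write $|n|=n_1+n_2+n_3$. A triangle is \emph{white} if $|n|=-\frac12$ and \emph{black} if $|n|=\frac12$. A \emph{lozenge of type $k$} consists of a white triangle $n$ and the black triangle $n+e_k$.

Lozenges of types $1$ and $2$ form nonintersecting paths with steps $(1,1)$ and $(1,0)$, respectively. The paths pass through points $(t,x)\in\Z\times(\Z+\frac12)$. Lozenges of type $3$ are the \emph{horizontal} ones.

The \emph{height function} $H$ increases by $1$ when we cross a path upwards. We extend it linearly to each unit triangle. Proportions $p=(p_1,p_2,p_3)$ of the three types of lozenges correspond to the gradient $(\partial_t,\partial_x)H=(-p_1,1-p_3)$, and we identify $p$ with this gradient. The possible gradients form a closed triangle $\Delta$.

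We consider simply connected tileable domains $\Omega_\eps$ of size of order $\eps^{-1}$, and denote macroscopic points by $\bx=(\sx_1,\sx_2,\sx_3)$ or $(\mathsf t,\sx)$. A deterministic function $h$ is the \emph{limit shape} if $\eps H(\cdot/\eps)\to h$ locally uniformly in probability. An interior point is \emph{liquid} if $h$ is differentiable there and $\nabla h\in\operatorname{int}\Delta$. We say that the tiling converges to a measure \emph{near} $\bx$ if, for all vertices $v_\eps$ with $\eps v_\eps\to\bx$, the tiling seen from $v_\eps$ converges to this measure in finite-dimensional distributions.

\subsection{Gibbs measures}

We recall some facts from \cite{Ke}, \cite{KOS}, \cite{Sh}; see also \cite{Go2}. Let $a_1,a_2,a_3>0$ and $Y=a_2+a_1\zeta$. Denote by $\Gamma_+$ and $\Gamma_-$ the arcs of the circle $|\zeta|=1$ on which $|Y|<a_3$ and $|Y|>a_3$, respectively. For $n\in\Z^3$ with $|n|=1$ set
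\begin{equation}\label{eq_G}
G_a(n)=\pm\frac1{a_3}\int_{\Gamma_\pm}\zeta^{n_1}\Bigl(-\frac{Y}{a_3}\Bigr)^{n_3-1}\frac{d\zeta}{2\pi i\zeta},
\end{equation}
with the upper sign for $n_3\ge1$ and the lower sign otherwise. This is the usual average of $\zeta_1^{n_1}\zeta_2^{n_2}\zeta_3^{n_3}/\sum a_k\zeta_k$ over the unit torus, after integration in $\zeta_3$. The translation-invariant Gibbs measure $\mu_a$ assigns to a collection of lozenges $(w_i,b_i)$ of types $k_i$ the probability
$$\prod_i a_{k_i}\cdot\det[G_a(b_i-w_j)].$$

If the $a_k$ are the sides of a nondegenerate triangle, then $\mu_a$ is the ergodic Gibbs measure $\mu(p)$ of slope $p$, where $\pi p_k$ is the angle opposite to $a_k$. Its \emph{complex slope} is the point $z$ of the upper half-plane with
$$|z|=a_1/a_2,\qquad |1-z|=a_3/a_2.$$
Otherwise $\mu_a$ is \emph{frozen}: all lozenges have the type with the largest $a_k$.

For a finite simply connected domain with weighted adjacency matrix $K(w,b)$, the corresponding probability is
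\begin{equation}\label{eq_Kenyon}
\prod_i K(w_i,b_i)\cdot\det[K^{-1}(b_i,w_j)].
\end{equation}

\subsection{Probability models}

The probability of a tiling is proportional to the product of the weights of its lozenges. Raising $H$ by $1$ at a vertex $v$ multiplies this product by a \emph{cube weight}. We always require the cube weights to be positive, and write them as $e^{\nu(v)}$. Then
\begin{equation}\label{eq_field}
{\rm Prob}\{H\}\propto\exp\sum_v\nu(v)H(v).
\end{equation}

In the integrable cases a lozenge of type $k$ centered at $\bx/\eps$ has weight $\phi_k=\phi_k(\sx_{k+1}-\sx_{k+2})$. We call such weights \emph{cubic} on an open set if the $\phi_k$ are smooth and nonzero there, and if there are smooth $\C^3$-valued functions $P_k=P_k(\sx_k)$ such that
\begin{equation}\label{eq_cubic}
\phi_1P_1+\phi_2P_2+\phi_3P_3=0,
\end{equation}
and $P_1,P_2,P_3$ span a plane that does not contain $P_3'$. These data may depend on $\eps$, provided that they converge smoothly to data of the same kind. We parameterize the projective line through $P_1,P_2,P_3$ by
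$$M_\bx(z)=\phi_1P_1+z\,\phi_2P_2.$$
There are two main examples.

\smallskip
\emph{The elliptic case.} Let $\sigma,\wp$ be the Weierstrass functions of a lattice $\Lambda=\overline\Lambda$. Take $c_k\in\C$ with $c_1+c_2+c_3=0$ and $\bar c_k\equiv c_k \pmod\Lambda$. Set
\begin{equation}\label{eq_elliptic}
\xi_k=c_k+\sx_k,\qquad \phi_k=\sigma(\xi_{k+1}-\xi_{k+2}).
\end{equation}
With $\delta_k=\xi_{k+1}-\xi_{k+2}$, the cube weight is
$$
\prod_{k=1}^3\frac{\sigma(\delta_k+\eps)}{\sigma(\delta_k-\eps)}
=q^3\prod_{k=1}^3\frac{\theta(\tilde u_k/q)}{\theta(q\tilde u_k)},
\qquad q=e^{2\pi i\eps/\varpi},\quad \tilde u_k=e^{-2\pi i\delta_k/\varpi}.
$$
Here $\varpi$ is a primitive period and $\theta$ is the corresponding multiplicative theta function. Thus \eqref{eq_elliptic} is the elliptic model of \cite[Appendix]{BGR} in a symmetric gauge, cf.\ \cite{Be}.

The cube weight is unchanged when the $\delta_k$ are shifted by periods with zero sum, so it is real. If the $\phi_k$ do not vanish in the domain, it is positive by continuity in $\eps$.

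Put $P(\xi)=\sigma(\xi)^3(1,\wp(\xi),\wp'(\xi))$ and $P_k=P(\xi_k)$. Then \eqref{eq_cubic} is the residue theorem for the elliptic function $P(\xi)/\prod_k\sigma(\xi-\xi_k)$. The condition on $P_3'$ holds because a line that meets a smooth cubic in three distinct points is not tangent to it.

\smallskip
\emph{The $q$-Racah case.} Here $\phi_1=\phi_2=1$ and $\phi_3(y)=\kappa\sq^{y/2}-\kappa^{-1}\sq^{-y/2}$, with $\sq\ne1$. We take
\begin{gather*}
P_1(y)=(1,-\kappa\sq^{y},\kappa^{-1}\sq^{-y}),\qquad
P_2(y)=(-1,\kappa^{-1}\sq^{y},-\kappa\sq^{-y}),\\
P_3(y)=(0,\sq^{-y/2},\sq^{y/2}).
\end{gather*}
Then $M_\bx(z)$ is proportional to $(\kappa v,u,1)$, where
\begin{equation}\label{eq_uv}
u=\frac{z\sq^{\mathsf t}-\kappa^2\sq^{2\sx}}{1-z\kappa^2\sq^{2\sx-\mathsf t}},\qquad
v=\frac{(1-z)\sq^{\sx}}{1-z\kappa^2\sq^{2\sx-\mathsf t}}.
\end{equation}
These are the variables of \cite[Theorem 2.1]{BGR}, with $\sq^{-\mathsf S}$ absorbed into $\kappa^2$.

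More generally, $\phi_3$ may be any nonvanishing solution of $\phi''=const\cdot\phi$. This includes the $q$-Hahn, Racah and uniform weights. Indeed, let $P_3=(0,\psi_1,\psi_2)$, where $\psi_1,\psi_2$ is a basis of solutions. Then $\phi_3(\sx_1-\sx_2)\psi_j(-\sx_1-\sx_2)$ is annihilated by $\partial_1\partial_2$. So it is a function of $\sx_1$ plus a function of $\sx_2$, and this gives $P_1$ and $P_2$.

\subsection{Results}

Consider the hexagon
$$0\le x_1\le S+N,\qquad -N\le x_2\le T-S,\qquad -T\le x_3\le0.$$
Let $\eps(N,S,T)\to(\mathsf N,\mathsf S,\mathsf T)$ with $\mathsf N>0$ and $0<\mathsf S<\mathsf T$. The parameters $c_k$ may depend on $\eps$, provided that they converge. On each side of the hexagon one of the $\xi_k$ is constant. Denote these six constants by
\begin{align*}
(\eta_1^+,\eta_2^+,\eta_3^+)&=\bigl(c_1+\eps(S+N),\ c_2+\eps(T-S),\ c_3-\eps T\bigr),\\
(\eta_1^-,\eta_2^-,\eta_3^-)&=(c_1,\ c_2-\eps N,\ c_3),
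\end{align*}
and set
$$\Theta^\pm(\xi)=\prod_{j=1}^3\sigma(\xi-\eta_j^\pm),\qquad\Theta=\Theta^+\Theta^-.$$
We keep the same notation for the limits of these quantities. Since $\sum_j\eta_j^\pm=\pm\eps N$, the function $\Theta/\sigma^6$ is elliptic. Hence $\Theta(\xi)=Q(P(\xi))$ for a quadratic form $Q$. It defines the conic through the six points $P(\eta_j^\pm)$.

\begin{theorem}\label{Th_hexagon}
Assume that the elliptic weights \eqref{eq_elliptic} do not vanish in the open hexagon. Then near every interior point $\bx$ the random tiling converges to $\mu_a$, where
\begin{equation}\label{eq_a}
a_k=|\sigma(\xi_{k+1}-\xi_{k+2})|\cdot|\Theta(\xi_k)|^{1/2},\qquad k=1,2,3.
\end{equation}
This measure is frozen if the quadratic equation
$$Q(M_\bx(z))=0$$
has real roots. Otherwise its complex slope is the root in the upper half-plane. The limit shape exists, and its gradient at $\bx$ is the slope of $\mu_a$.
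\end{theorem}

The weights are allowed to vanish at vertices of the hexagon. The next theorem requires no special form of the weights or of the domain.

\begin{theorem}\label{Th_general}
Consider measures \eqref{eq_field} on tilings of domains $\Omega_\eps$. Suppose that they have a limit shape $h$ in a neighborhood of a liquid point $\bx$, and let $\eps v_\eps\to\bx$. Assume that for some constants $\alpha,c,C>0$
\begin{equation}\label{eq_Morrey}
\sum_{\|v-v_\eps\|_\infty\le r}|\nu(v)|\le C\,r\,(\eps r)^\alpha,\qquad 1\le r\le c/\eps.
\end{equation}
Then the tiling seen from $v_\eps$ converges to $\mu(\nabla h(\bx))$.
\end{theorem}

Condition \eqref{eq_Morrey} holds with $\alpha=1$ if $\nu=O(\eps)$, and in particular for cubic weights. By H\"older's inequality it holds with $\alpha=1-2/s$ if the field $\nu/\eps$ is bounded in $L^s$, that is, if
$$\eps^2\sum_v|\nu(v)/\eps|^s\le C,\qquad s>2.$$

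The existence of a limit shape is a mild assumption. The concentration estimate of \cite{CEP} uses only the monotone coupling recalled in Section \ref{Section_general}, so it applies to all measures \eqref{eq_field}. By the Arzel\`a--Ascoli theorem, every sequence of such measures has a subsequence with a limit shape.

\begin{Remark}
The theorem fails for $\alpha=0$ and for $s=2$. Take $\nu(v_\eps)=\log2$ and $\nu=0$ elsewhere. The density with respect to the uniform measure is $e^{O(1/\eps)}$, so by \cite{CKP} the limit shape does not change. However, the two tilings of the unit hexagon around $v_\eps$ now have probabilities in the ratio $2:1$, while under $\mu(p)$ they are equally likely.
\end{Remark}

\begin{theorem}\label{Th_polygon}
Let $\Omega_\eps$ be tileable simple lattice polygons with a fixed number of sides. Assume that the vertices of $\eps\Omega_\eps$ converge to those of a simple polygon with the same number of sides, and that the weights are cubic in a neighborhood of this polygon. Let $h$ be a limit shape, possibly along a subsequence. Then there is a nonzero homogeneous polynomial $Q$ on $\C^3$ with the following property. Near every liquid point $\bx$ the tiling converges to $\mu(\nabla h(\bx))$, and the complex slope $z$ of this measure satisfies
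$$Q(M_\bx(z))=0.$$
\end{theorem}

In the $q$-Racah case this is a polynomial relation between the variables \eqref{eq_uv}. Its existence is the question raised at the end of \cite[Section 2.4]{BGR}.

\section{Weight sums}\label{Section_sums}

In this section and the next one we work under the assumptions of Theorem \ref{Th_hexagon}.

Let $I_k$ be the open segment with endpoints $\eta_k^\pm$. The range of $\xi_k-\xi_l$ on the open hexagon is all of $I_k-I_l$, so the three segments are disjoint modulo $\Lambda$. Two of them lie on the same circle of real points of $\C/\Lambda$, and each segment is shorter than the other two together. Therefore each one is shorter than the real period. It follows that $\Theta$ has no zeros on $I_1\cup I_2\cup I_3$. The same is true in the limit $\eps\to0$.

A tiling is a family of $N$ nonintersecting paths through the sections
$$\X_t=\{x\in\Z+\tfrac12:\ \max(0,t+S-T)<x<\min(t,S)+N\},\qquad0\le t\le T.$$
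Every $N$-point subset of $\X_t$ occurs in some tiling. Below, $\xi_k$ is evaluated at the point $(\eps t,\eps x)$, and $y=(\xi_1-\xi_2)/2$. Thus
$$\xi_1=y-\xi_3/2,\qquad \xi_2=-y-\xi_3/2.$$
Divide the weight of a tiling by the product of the weights of all possible horizontal lozenges. Up to a constant, the result is the product over all steps of the entries of the two-diagonal $\X_t\times\X_{t+1}$ matrices
$$
A_t(x,x+1)=\frac{\sigma(\xi_2-\xi_3+\eps/2)}{\sigma(2y)},\qquad
A_t(x,x)=\frac{\sigma(\xi_3-\xi_1-\eps/2)}{\sigma(2y)}.
$$
The cube weights are the ratios of the weights of two-step paths with common endpoints. They are positive, so there are numbers $\chi_t(x)$ of modulus $1$ with
$$A_t(x,x')=|A_t(x,x')|\,\chi_{t+1}(x')/\chi_t(x).$$

Denote by $R_t$ the image of $A_t\cdots A_{T-1}$, and by $L_t$ the image of $A_{t-1}^{\top}\cdots A_0^{\top}$. By the Lindstr\"om--Gessel--Viennot lemma, the maximal minors of these products are the weight sums to the right and to the left of the section. Hence $\chi_tR_t$ and $\chi_t^{-1}L_t$ are $N$-dimensional subspaces of $\C^{\X_t}$ with strictly positive Pl\"ucker coordinates.

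Let $\mathcal E$ be the space of functions $\sigma(y)^{2N-2}F(\wp(y))$, where $F$ is a polynomial of degree less than $N$. The operators in the next lemma go back to \cite{Sk}.

\begin{lemma}\label{Lemma_Sklyanin}
Let $\Phi(y)=const\cdot\prod_{j=1}^4\sigma(y-d_j)$ with $\sum d_j=\eps(N-1)$. Then $\mathcal E$ is preserved by the operator
$$(\mathcal D_\Phi f)(y)=\frac{\Phi(y)f(y+\eps/2)-\Phi(-y)f(y-\eps/2)}{\sigma(2y)}.$$
\end{lemma}

\begin{proof}
The function $\Phi(y)f(y+\eps/2)/\sigma(y)^{2N+2}$ is elliptic. Its only pole is at $0$ and has order at most $2N+2$. Hence its odd part is $\wp'$ times a polynomial in $\wp$ of degree less than $N$. It remains to note that $f$ is even and $\sigma(2y)=-\wp'(y)\sigma(y)^4$.
\end{proof}

Define nonzero numbers $r^\pm_t(x)$ by the following products over integers $i$:
$$r_t^\pm(x)=\prod_{0<i<x}\Theta^\pm(c_1+\eps i)\prod_{-N<i<t-x}\Theta^\pm(c_2+\eps i).$$

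\begin{proposition}\label{Prop_LR}
As spaces of functions on $\X_t$,
$$R_t=r_t^+\,\mathcal E,\qquad L_t=\frac{\sigma(2y)}{r_t^-}\,\mathcal E.$$
\end{proposition}

\begin{proof}
If $y$ and $y'$ correspond to distinct points of $\X_t$, then $\sigma(y-y')\sigma(y+y')\ne0$ by the properties of $I_1,I_2$. The sections $\X_0$ and $\X_T$ have $N$ points each. The functions $\prod_{j\ne i}\sigma(y-y_j)\sigma(y+y_j)\in\mathcal E$ show that on these two sections $\mathcal E$ restricts to the space of all functions.

For $f\in\mathcal E$, direct substitution gives
\begin{align*}
A_t\bigl(r_{t+1}^+f\bigr)&=r_t^+\,\mathcal D_\Phi f,&
\Phi(y)&=\sigma(\xi_2-\xi_3+\tfrac\eps2)\,\Theta^+(\xi_1+\tfrac\eps2),\\
A_{t-1}^\top\Bigl(\frac{\sigma(2y)f}{r_{t-1}^-}\Bigr)&=\frac{\sigma(2y)}{r_t^-}\,\mathcal D_\Psi f,&
\Psi(y)&=\sigma(\xi_3-\xi_1+\tfrac\eps2)\,\Theta^-(\xi_2-\tfrac\eps2).
\end{align*}
Here we used that $y\mapsto-y$ interchanges $\xi_1$ and $\xi_2$. The identities hold at the ends of $\X_t$ as well. Indeed, a step that crosses the boundary has its midpoint on a side of the hexagon, and the corresponding factor $\Theta^\pm$ vanishes there.

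Since $\sum\eta_j^\pm=\pm\eps N$, both $\Phi$ and $\Psi$ satisfy the assumption of Lemma \ref{Lemma_Sklyanin}. By induction, $R_t$ and $L_t$ are contained in the stated spaces. Comparing dimensions gives equality.
\end{proof}

Thus $R_t=g_tL_t$ with $g_t=r_t^+r_t^-/\sigma(2y)$. Compare the Pl\"ucker coordinates of $\chi_tR_t$ and $\chi_t^{-1}L_t$. We see that the product of $\chi_t^2g_t$ over an $N$-point subset has an argument independent of the subset. For $0<t<T$ the section has more than $N$ points, and therefore
\begin{equation}\label{eq_phase}
\chi_t^2g_t\ \text{ has constant argument on }\X_t.
\end{equation}
It follows that $\chi_tR_t=|g_t|\chi_t^{-1}L_t$. For $t=0$ and $t=T$ this equality is trivial. Set
$$V_t=|g_t|^{-1/2}\chi_tR_t,\qquad U_t(x,x')=|A_t(x,x')|\,\Bigl|\frac{g_{t+1}(x')}{g_t(x)}\Bigr|^{1/2}.$$
We have proved the following statement.

\begin{proposition}\label{Prop_UV}
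The step weights $U_t$ define the same measure on tilings as $A_t$. The spaces $V_t$ have strictly positive Pl\"ucker coordinates, and
$$U_tV_{t+1}=V_t,\qquad U_t^*V_t=V_{t+1}.$$
If $(\eps t,\eps x)$ tends to an interior point, then, with $a_k$ given by \eqref{eq_a},
$$U_t(x,x+1)\to\beta_1:=\frac{a_1}{|\phi_3|},\qquad U_t(x,x)\to\beta_2:=\frac{a_2}{|\phi_3|}.$$
\end{proposition}

\section{Correlation kernel. Bulk limit for the hexagon}

\subsection{Inverse Kasteleyn matrix}

Let $\Pi_t$ be the orthogonal projection onto $V_t$. The Jacobi matrix $J_t=U_tU_t^*$ maps $V_t$ onto itself. Denote by $\lambda_t>0$ its smallest eigenvalue on $V_t$.

\begin{proposition}\label{Prop_top}
We have $\mathbf 1_{(\lambda_t,\infty)}(J_t)\le\Pi_t\le\mathbf 1_{[\lambda_t,\infty)}(J_t)$.
\end{proposition}

\begin{proof}
All minors of $U_t$ are nonnegative, so the matrix $\wedge^NJ_t$ has nonnegative entries. The Pl\"ucker vector of $V_t$ is a strictly positive eigenvector of this matrix. By the Perron--Frobenius theorem, its eigenvalue $\det(J_t|_{V_t})>0$ is the spectral radius. The latter is the product of the $N$ largest eigenvalues of $J_t$. Hence no eigenvalue on $V_t^\perp$ exceeds $\lambda_t$.
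\end{proof}

We identify a triangle with the midpoint $(t,x)$ of its vertical side. White triangles have $0\le t<T$, and black ones have $0<t\le T$. Give the horizontal lozenges weight $1$. The Kasteleyn matrix then acts by
$$(Kf)_t=f_t+U_tf_{t+1},\qquad 0\le t<T,\qquad f_0=0.$$
Put $W_t=U_t^*J_t^{-1}\Pi_t$, where the inverse is taken on $V_t$.

\begin{proposition}\label{Prop_inverse}
The block of $K^{-1}$ with rows in $\X_t$ and columns in $\X_s$ is
$$
K^{-1}_{t,s}=\begin{cases}
(-1)^{s-t}\,U_t\cdots U_{s-1}(1-\Pi_s),&t\le s,\\
(-1)^{t-s-1}\,W_{t-1}\cdots W_s,&t>s.
\end{cases}
$$
\end{proposition}

\begin{proof}
By Proposition \ref{Prop_UV}, $U_t$ maps $V_{t+1}^\perp$ into $V_t^\perp$. Since $V_0^\perp=0$, the first expression vanishes for $t=0$, as required. Further, $U_tW_t=\Pi_t$, and the image of $W_t$ is $V_{t+1}$. Therefore $K^{-1}_{t,s}+U_tK^{-1}_{t+1,s}=\delta_{t,s}$.
\end{proof}

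\subsection{Proof of Theorem \ref{Th_hexagon}}

Let $\eps t\to\mathsf t\in(0,\mathsf T)$, and pass to a subsequence along which $\lambda_t\to\gamma^2\in[0,\infty]$. Choose an interior point of the section and shift the variable $x$ so that this point is at the origin. Extend all matrices by zero to $\ell^2(\Z)$.

On finitely supported vectors, $U_t$ and $J_t$ converge to the Fourier multipliers $Y=\beta_2+\beta_1\zeta$ and $|Y|^2$. The second operator is bounded and has no eigenvalues. By \cite[Theorems VIII.24, VIII.25]{RS}, the spectral projections of $J_t$ on fixed half-lines converge strongly. Proposition \ref{Prop_top} now gives
\begin{equation}\label{eq_Pi}
\Pi_t\to\mathbf 1_{|Y|>\gamma}
\end{equation}
weakly. The convergence is also strong, because all these operators are projections. If $0<\gamma<\infty$, then $\|W_t\|\le\lambda_t^{-1/2}$ is bounded, and on $V_t$ the matrix $J_t^{-1}$ agrees with a fixed bounded continuous function of $J_t$. Therefore
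\begin{equation}\label{eq_W}
W_t\to Y^{-1}\mathbf 1_{|Y|>\gamma}\quad\text{strongly}.
\end{equation}

Let us find $\gamma$. By \eqref{eq_Pi}, the density $\Pi_t(x,x)$ of the paths converges to the normalized length $\rho(\sx)$ of the arc $|Y|>\gamma$. This is a continuous function on the open section. Its integral equals $\mathsf N$, which is positive and smaller than the length of the section. Hence $0<\rho<1$ at some point.

At this point $\beta_1,\beta_2,\gamma$ are the sides of a nondegenerate triangle. By \eqref{eq_Kenyon}, \eqref{eq_Pi} and \eqref{eq_W}, the probabilities of the three lozenges that can cover a given white triangle converge to their values $p_1,p_2,p_3>0$ under $\mu_{(\beta_1,\beta_2,\gamma)}$. By the law of sines,
$$\beta_2:\gamma=\sin\pi p_2:\sin\pi p_3.$$

Now we use symmetry. A cyclic permutation of the indices turns our model into a model of the same kind, and it permutes the numbers \eqref{eq_a}. So we may repeat the argument for the section $x_1=const$ through the same white triangle, along a further subsequence. The limiting density of paths on that section is $1-p_1\in(0,1)$. We conclude that $p$ is also the slope of $\mu_{(\gamma',a_2,a_3)}$ for some $\gamma'\in(0,\infty)$. Thus $\beta_2:\gamma=a_2:a_3$, that is,
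$$\gamma=a_3/|\phi_3|=|\Theta(\xi_3)|^{1/2}.$$
The right-hand side depends only on $\mathsf t$. Therefore $\lambda_t\to|\Theta(\xi_3)|$ whenever $\eps t\to\mathsf t$, with no need for subsequences.

Take an arbitrary interior point. Let $b=(t,x)$ and $w=(s,x')$ be triangles near it, at bounded distance from each other. The difference $n=b-w$ of their labels has $n_1=x-x'$ and $n_3=s-t+1$. Substituting \eqref{eq_Pi} and \eqref{eq_W} into Proposition \ref{Prop_inverse} and comparing with \eqref{eq_G}, we get
$$K^{-1}(b,w)\to\gamma^{n_3}G_{(\beta_1,\beta_2,\gamma)}(n).$$
The triple $(\beta_1,\beta_2,\gamma)$ is proportional to $a$. By \eqref{eq_Kenyon}, the tiling converges to $\mu_a$.

The height $H(t,x)$ counts the points of a determinantal process with Hermitian kernel $\Pi_t$ in an interval. Its variance is thus at most $N$. By dominated convergence, $\eps\,\mathbb EH$ converges to a function whose gradient is the slope of $\mu_a$; this slope is continuous in $\bx$. Height functions are uniformly Lipschitz, so this function is the limit shape.

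It remains to identify the equation. By \eqref{eq_phase}, the number $A_t(x,x')^2g_{t+1}(x')$ has the same argument for $x'=x$ and for $x'=x+1$. In the limit this says that $\phi_1^2\Theta(\xi_1)$ and $\phi_2^2\Theta(\xi_2)$ have the same argument. By symmetry, so does $\phi_3^2\Theta(\xi_3)$. Hence the numbers $Q(\phi_kP_k)=\phi_k^2\Theta(\xi_k)$ are proportional to $a_k^2$. Using \eqref{eq_cubic} we obtain
$$Q(M_\bx(z))=const\cdot\bigl(a_1^2+(a_3^2-a_1^2-a_2^2)z+a_2^2z^2\bigr).$$
The roots are nonreal exactly when the $a_k$ satisfy the strict triangle inequalities. In that case $|z|=a_1/a_2$ and $|1-z|=a_3/a_2$. \qed

\section{Bulk limits for arbitrary weights}\label{Section_general}

In this section we prove Theorem \ref{Th_general}. We show that the height function stays nearly affine down to a scale at which the field $\nu$ is negligible.

\subsection{Preliminaries}

Write $B_r=[-r,r]^2$. A Lipschitz function on a convex set is \emph{admissible} if its gradient lies in $\Delta$ almost everywhere. Equivalently,
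\begin{equation}\label{eq_adm}
w(v)-w(v')\le d(v-v'),\qquad d(t,x)=\max(0,x,x-t).
\end{equation}
Height functions are the integer-valued solutions of \eqref{eq_adm} on the lattice. In particular, $\lfloor w\rfloor$ is a height function if $w$ is admissible. A solution of \eqref{eq_adm} on any set extends to the plane by the formula $\inf_{v'}(w(v')+d(v-v'))$, which preserves integrality on the lattice.

The heat-bath dynamics for \eqref{eq_field} preserves the order of height functions and commutes with adding constants. This gives the standard \emph{monotone coupling}: if two boundary conditions differ by at most an integer $k$, then the random height functions can be coupled so that they differ by at most $k$ everywhere.

We need the entropy function
$$\Ent(p)=-\frac1\pi\sum_{k=1}^3\int_0^{\pi p_k}\log(2\sin s)\,ds,\qquad p\in\Delta.$$
It is nonnegative, concave and H\"older continuous. Inside $\Delta$ it is smooth, with negative definite Hessian.

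Finally, we use the following special case of \cite[Theorems 1.5 and 3.15]{A}.

\begin{theorem}[Aggarwal]\label{Th_Aggarwal}
Let $p\in\operatorname{int}\Delta$. Consider uniformly random height functions on $B_r$ whose boundary values differ by $o(r)$ from an affine function with gradient $p$. As $r\to\infty$, the tiling seen from the origin converges to $\mu(p)$.
\end{theorem}

\subsection{A quantitative variational principle}

\begin{proposition}\label{Prop_variational}
There are absolute constants $C_0,r_*$ with the following property. Let $r\ge r_*$ be an integer, and suppose that
$$(\log r)^{-10}\le\tau\le\tfrac12,\qquad\sum_{v\in B_r}|\nu(v)|\le\tau r.$$
Let $H$ have the law \eqref{eq_field} on $B_r$, with any fixed boundary values. Then with probability at least $1-e^{-r}$ there is an admissible function $u$ such that $|u-H|\le C_0\tau r$ and
$$\int_{B_r}\Ent(\nabla w)\le\int_{B_r}\Ent(\nabla u)+C_0\tau r^2$$
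for all admissible $w$ with $|w-u|\le\tau^3r$ on $\partial B_r$.
\end{proposition}

\begin{proof}
Any fixed negative power of $r$ is negligible compared with any fixed power of $\tau$. We use this without further comment. Set $m=\lfloor r^{1/4}\rfloor$.

First we relax the boundary condition. Let $\ell_*$ be the linear function whose gradient is the center of $\Delta$, so that $d(v)-\ell_*(v)\ge c\|v\|$. Let $G_0$ be an admissible extension of the boundary values, normalized so that $|G_0|\le Cr$ on $B_r$. Put $G=(1-\tau)G_0+\tau\ell_*$. Let $H'$ have the law \eqref{eq_field} with boundary values $\lfloor G\rfloor$. We couple it with $H$ so that $|H-H'|\le C\tau r$. Denote by $Z$ the number of height functions with boundary values $\lfloor G\rfloor$.

We claim that every admissible $w$ with $|w-G|\le2\tau^3r$ on $\partial B_r$ satisfies
\begin{equation}\label{eq_lower}
\log Z\ge\int_{B_r}\Ent(\nabla w)-C\tau r^2.
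\end{equation}
Extend $w$ to the plane, and let $\tilde w$ be the mollification of $(1-\tau)w+\tau G$ at scale $r^{1/2}$. Then $|D^2\tilde w|\le Cr^{-1/2}$, and $|\tilde w-\lfloor G\rfloor|\le3\tau^3r$ on $\partial B_r$. Moreover,
\begin{equation}\label{eq_slack}
\tilde w(v)-\tilde w(v')\le d(v-v')-c\tau^2\|v-v'\|.
\end{equation}
By concavity, $\int_{B_r}\Ent(\nabla\tilde w)\ge\int_{B_r}\Ent(\nabla w)-C\tau r^2$.

Place $m\times m$ lattice squares in a grid, with gaps of width $\lceil\tau m\rceil$. Keep those inside $B_r$ whose distance from $\partial B_r$ is at least $C'\tau r$. They cover all of $B_r$ except for an area $O(\tau r^2)$. On each square $\tilde w$ is affine up to $O(1)$. Choose on each square a height function within $Cm^{4/5}$ of $\tilde w$.

If $C'$ is large enough, these choices and the boundary values together satisfy \eqref{eq_adm}. Indeed, the last term in \eqref{eq_slack} is at least $c\tau^3m$ in absolute value between different squares, and at least $cC'\tau^3r$ between a square and the boundary. So every choice extends to a height function counted by $Z$. Lemma \ref{Lemma_lower} bounds the number of choices from below, and \eqref{eq_lower} follows.

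Next, extend $H'$ admissibly to the plane. Let $u(v)$ be its average over $v+[0,m]^2$. Then $u$ is admissible, $|u-H'|\le Cm$, and $\nabla u$ is $C/m$-Lipschitz. Fix one of the $m^2$ partitions of the plane into a grid of $m\times m$ lattice squares. Set
$$\Sigma(H')=m^2\sum\Ent(\nabla u(v)),$$
where the sum is over the squares $v+[0,m]^2$ of this grid that lie in $B_r$.

The sum $\Sigma$ is determined by the values of $H'$ outside the interiors of these squares. There are at most $\exp(Cr^2/m)$ possibilities for those values. By Lemma \ref{Lemma_upper}, each of them has at most $\exp(\Sigma+Cr^2m^{-1/2})$ completions. The bound on $\nu$ shows that each height function has probability at most $e^{C\tau r^2}/Z$. Hence, for a large constant $C''$,
$${\rm Prob}\{\Sigma\le\log Z-C''\tau r^2\}\le e^{-\tau r^2}.$$
Take the union bound over all $m^2$ grids and then average over them. With probability at least $1-e^{-r}$ we get
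$$\int_{B_r}\Ent(\nabla u)\ge\log Z-C\tau r^2.$$
Since $|u-G|\le\tau^3r$ on $\partial B_r$, the proposition follows from \eqref{eq_lower}.
\end{proof}

\subsection{Improvement of flatness}

Denote by $\|f\|_\theta$ the root mean square of $f$ over $B_\theta$. For functions with a bounded Lipschitz constant and $\|f\|_1\le1$ we have
\begin{equation}\label{eq_sup}
\sup_{B_1}|f|\le C\|f\|_1^{1/2}.
\end{equation}

\begin{lemma}\label{Lemma_flat}
Let $\mathcal K\subset\operatorname{int}\Delta$ be compact. There is $C_1$ such that for every sufficiently small $\theta$, and for all $\eta$ small enough in terms of $\theta$, the following holds. Let $u$ be admissible on $B_1$, and let $\ell$ be affine, with $\nabla\ell\in\mathcal K$ and $\|u-\ell\|_1\le2\eta$. Assume that
$$\int_{B_1}\Ent(\nabla w)\le\int_{B_1}\Ent(\nabla u)+C_0\eta^3$$
for all admissible $w$ with $|w-u|\le\eta^9$ on $\partial B_1$. Then there is an affine function $\ell'$ with
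$$|\nabla\ell'-\nabla\ell|\le C_1\eta,\qquad\|u-\ell'\|_\theta\le\theta\eta/8.$$
\end{lemma}

\begin{proof}
Consider a sequence of such triples $(u,\ell,\eta)$ with $\eta\to0$ and $p_\eta=\nabla\ell\to p$. Put $f_\eta=(u-\ell)/\eta$ and
$$F_\eta(X)=\eta^{-2}\bigl(\Ent(p_\eta)+\eta\nabla\Ent(p_\eta)\cdot X-\Ent(p_\eta+\eta X)\bigr).$$
On its domain $F_\eta$ is convex and satisfies $c|X|^2\le F_\eta(X)\le C|X|^2$. It converges locally in $C^1$ to the positive definite quadratic form $F(X)=-\frac12D^2\Ent(p)(X,X)$. We show that a subsequence of $f_\eta$ converges in $L^2_{\rm loc}$ to a solution of
\begin{equation}\label{eq_harmonic}
\operatorname{div}\bigl(D^2\Ent(p)\nabla f\bigr)=0.
\end{equation}

Let $\psi=\frac12(1-t^2)(1-x^2)$, $\chi_\eta=(\psi+\eta^{1/4})^{36}$ and $\chi=\psi^{36}$. For a smooth function $\varphi$ on the closed square, consider
$$w=\ell+\eta\bigl((1-\chi_\eta)f_\eta+\chi_\eta\varphi\bigr).$$
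Its gradient is
$$\nabla w=p_\eta+\eta\bigl((1-\chi_\eta)\nabla f_\eta+\chi_\eta X_\eta\bigr),\qquad
X_\eta=\nabla\varphi+(\varphi-f_\eta)\frac{\nabla\chi_\eta}{\chi_\eta}.$$
By \eqref{eq_sup}, $|\eta f_\eta|\le C\eta^{1/2}$, and so $|\eta X_\eta|=O(\eta^{1/4})$. Thus $\nabla w$ is a convex combination of two points of $\Delta$, and $w$ is admissible. On the boundary $\chi_\eta=\eta^9$, so that $|w-u|\le\eta^9$ there.

Apply the hypothesis to $w$. The term linear in $\nabla w-\nabla u$ integrates to $O(\eta^9)$. By the convexity of $F_\eta$ we obtain
\begin{equation}\label{eq_compare}
\int\chi_\eta F_\eta(\nabla f_\eta)\le\int\chi_\eta F_\eta(X_\eta)+O(\eta).
\end{equation}
Note that $|\nabla\chi_\eta|^2/\chi_\eta\le C(\psi+\eta^{1/4})^{34}$. Taking $\varphi=0$, we see that $\int\chi_\eta|\nabla f_\eta|^2$ is bounded. Along a subsequence, therefore, $f_\eta\to f$ weakly in $H^1_{\rm loc}$ and strongly in $L^2_{\rm loc}$. The limit satisfies $\|f\|_1\le2$ and $\int\chi|\nabla f|^2<\infty$.

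We now pass to the limit in \eqref{eq_compare}. The weight $|\nabla\chi_\eta|^2/\chi_\eta$ is small near the boundary, so $\chi_\eta^{1/2}X_\eta$ converges strongly in $L^2(B_1)$. Dominated convergence then applies to the right-hand side. On the left we use
$$F_\eta(\nabla f_\eta)\ge F_\eta(X)+\nabla F_\eta(X)\cdot(\nabla f_\eta-X)$$
with a bounded compactly supported vector field $X$, and afterwards let $X$ approximate $\nabla f$. The result is
\begin{equation}\label{eq_limit_compare}
\int\chi F(\nabla f)\le\int\chi F\Bigl(\nabla\varphi+(\varphi-f)\frac{\nabla\chi}{\chi}\Bigr).
\end{equation}

Since $\chi$ decreases along rays, dilation and mollification approximate $f$ by smooth functions in the norm $(\int\chi|\nabla\varphi|^2+\int\varphi^2)^{1/2}$. Hence \eqref{eq_limit_compare} holds for $\varphi=f+s\varphi_0/\chi$, where $s\in\mathbb R$ and $\varphi_0$ is any test function. For this choice the argument of $F$ on the right is $\nabla f+s\nabla\varphi_0/\chi$. Differentiating at $s=0$ gives \eqref{eq_harmonic}.

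Interior estimates for \eqref{eq_harmonic} give $|\nabla f(0)|\le C_1$ and $\|f-\ell_f\|_\theta\le C_1\theta^2$ for $\theta\le\frac12$. Here $\ell_f$ is the affine Taylor polynomial of $f$ at $0$, and $C_1$ depends only on $\mathcal K$. If $C_1\theta<\frac18$, then $\ell'=\ell+\eta\ell_f$ has the required properties for all late terms of our subsequence. So there is no sequence of counterexamples with $\eta\to0$.
\end{proof}

\subsection{Proof of Theorem \ref{Th_general}}

Move $v_\eps$ to the origin. Let $p=\nabla h(\bx)$, and let $\mathcal K\subset\operatorname{int}\Delta$ be a compact neighborhood of $p$. Fix $\theta$ as in Lemma \ref{Lemma_flat}, with $\theta^{-1}\in\Z$ and $\theta^\alpha\le2^{-6}$. Given a power $r_0$ of $\theta^{-1}$ and a number $\eta_0>0$, set
$$r_k=\theta^kr_0,\qquad\eta_k=\frac{\eta_0}{(k+1)^2},\qquad H_k(v)=\frac{H(r_kv)}{r_k}.$$
We choose $\eta_0\to0$ and $r_0\le c/\eps$, depending on $\eps$, so that
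$$\eta_0\ge\frac1{\log(1/\eps)},\qquad r_0\ge\eps^{-1/2},\qquad C(\eps r_0)^\alpha\le\eta_0^3,$$
where $C$ is the constant in \eqref{eq_Morrey}. We also require that, with probability tending to $1$, $\|H_0-\ell_0\|_1\le\eta_0$ for an affine $\ell_0$ with gradient $p$. Such a choice is possible. Indeed, $h$ is differentiable at $\bx$, so for fixed $\eta_0$ it suffices to take $\eps r_0$ comparable to a small constant. We then let $\eta_0$ decrease slowly enough.

Let $k_*$ be the first index with $r_{k_*}\le\eps^{\alpha/(4+2\alpha)}$. Then $k_*=O(\log(1/\eps))$. For $k\le k_*$ and small $\eps$ we have $\eta_k^3\ge(\log r_k)^{-10}$, and \eqref{eq_Morrey} gives
$$\sum_{B_{r_k}}|\nu|\le2^{-6k}\eta_0^3r_k\le\eta_k^3r_k.$$
Apply Proposition \ref{Prop_variational} with $\tau=\eta_k^3$ in each $B_{r_k}$, conditionally on the configuration outside. With probability tending to $1$, its conclusion holds for all $k\le k_*$ simultaneously. We work on this event.

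Suppose that $\|H_k-\ell_k\|_1\le\eta_k$, where $\ell_k$ is affine and $\nabla\ell_k\in\mathcal K$. The rescaled function $u$ from the proposition is within $C_0\eta_k^3$ of $H_k$, so Lemma \ref{Lemma_flat} applies to it. We get
$$\|H_k-\ell'\|_\theta\le\theta\eta_k/8+C_0\eta_k^3\le\theta\eta_k/4.$$
After rescaling, this yields an affine $\ell_{k+1}$ with
$$\|H_{k+1}-\ell_{k+1}\|_1\le\eta_k/4\le\eta_{k+1},\qquad|\nabla\ell_{k+1}-\nabla\ell_k|\le C_1\eta_k.$$
All gradients stay within $2C_1\eta_0$ of $p$, so the induction continues up to $k_*$.

Put $r=r_{k_*}$ and note that $r\to\infty$. By \eqref{eq_sup}, with probability tending to $1$ the values of $H$ on $\partial B_r$ are within $o(r)$ of an affine function with gradient $p$. Given these values, the exponent in \eqref{eq_field} varies by at most
$$Cr\sum_{B_r}|\nu|\le Cr^{2+\alpha}\eps^\alpha\le C\eps^{\alpha/2}.$$
Thus the conditional law in $B_r$ is uniform up to $o(1)$ in total variation. Theorem \ref{Th_Aggarwal} applies to every sequence of such boundary values, and this completes the proof. \qed

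\section{Polygonal domains}

In this section we prove Theorem \ref{Th_polygon}. Cubic weights have $\nu=O(\eps)$, so the local convergence follows from Theorem \ref{Th_general}. It remains to construct $Q$. From now on $K$ is the Kasteleyn matrix of $\Omega_\eps$ with the weights $\phi_k$.

\subsection{Inverse Kasteleyn matrix near a liquid point}

Let $\bx$ be a liquid point with local limit $\mu_a$ and complex slope $z$. In limit formulas, $\phi_k$ and $P_k$ stand for the values at $\bx$. Set
$$G(n)=G_a(n)\prod_k(a_k/\phi_k)^{n_k}.$$

\begin{lemma}\label{Lemma_Kinv}
If $w$ is a white triangle with $\eps w\to\bx$, then $K^{-1}(w+n,w)\to G(n)$ for every $n\in\Z^3$ with $|n|=1$.
\end{lemma}

\begin{proof}
Formula \eqref{eq_Kenyon}, with the constant weights $\phi_k$ and the kernel $G$, gives the probabilities of $\mu_a$. This proves the claim for adjacent triangles. We proceed by induction on the distance in the dual graph.

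Let $w=w_0,b_0,w_1,\dots,w_j,b_j=w+n$ be a shortest path. Apply \eqref{eq_Kenyon} to the lozenges $(w_i,b_i)$, $0\le i\le j$. Their probability converges. By induction, so do all entries of the determinant other than $K^{-1}(b_j,w_0)$. Up to sign and nonzero weights, the cofactor of this entry is the probability of the lozenges $(w_{i+1},b_i)$, $0\le i<j$. It suffices to show that the latter probability is positive under $\mu_a$.

Along a shortest path each coordinate of the label is monotone. Consequently these lozenges either all have the same type, or, after a rotation, are consecutive steps of one path. In both cases they are part of a tiling of the plane. Under $\mu_a$, with positive probability the heights on the boundary of a large square are close to a plane with gradient in $\operatorname{int}\Delta$. By the extension property \eqref{eq_adm}, such boundary values are compatible with our pattern. The Gibbs property finishes the proof.
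\end{proof}

Let $\zeta_0$ be the common endpoint of $\Gamma_\pm$ in the upper half-plane. Put
$$\omega=\bigl(\zeta_0,\,1,\,-(a_2+a_1\zeta_0)/a_3\bigr),\qquad
E_\pm(n)=\prod_k\bigl(a_k\omega_k^{\pm1}/\phi_k\bigr)^{n_k}.$$
Then $|\omega_k|=1$ and $-a_1\zeta_0/a_2=\bar z$.

\begin{lemma}\label{Lemma_CD}
For $n\in\Z^3$ with $|n|=0$,
$$n_1\phi_2\,G(n+e_2)-n_2\phi_1\,G(n+e_1)=\frac{E_+(n)-E_-(n)}{2\pi i}.$$
\end{lemma}

\begin{proof}
We have $n_1a_2-n_2a_1\zeta=n_1Y+n_3a_1\zeta$. So \eqref{eq_G} gives
$$n_1a_2G_a(n+e_2)-n_2a_1G_a(n+e_1)=\mp\frac1{2\pi i}\int_{\Gamma_\pm}d\bigl(\zeta^{n_1}(-Y/a_3)^{n_3}\bigr).$$
Evaluate at the endpoints and multiply by $\prod(a_k/\phi_k)^{n_k}$.
\end{proof}

\subsection{Difference operators}

Following \cite{O}, we extend the domain to other levels $|n|$ of the lattice $(\Z+\frac12)^3$. Let $\pi(n)=\eps\bigl(n-\frac{|n|}3(1,1,1)\bigr)$ be the projection to the macroscopic plane.

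The polygon $\eps\Omega_\eps$ can be obtained from a large lattice triangle by removing a bounded number of lattice triangles. These may overlap and may have either orientation. To see this, place triangles of a small fixed size in all exterior sectors at the vertices, and along the outer side of each edge, with overlaps. They cover the exterior part of a fixed neighborhood of the boundary. The rest of the exterior, within the large closed triangle, is covered by the interiors of a fixed finite family of triangles at positive distance from the polygon. We round these to the lattice.

A lattice triangle $\{x_k\ge j_k\text{ for all }k\}$ consists of the unit triangles whose labels lie in the orthant $\{n_k>j_k\text{ for all }k\}$. The same holds for the other orientation, with the inequalities reversed. Let $\widetilde\Omega$ be the orthant of the large triangle with the orthants of the other triangles removed. This set has the following properties.

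\begin{enumerate}
\item Its points with $|n|=\pm\frac12$ are the unit triangles of $\Omega_\eps$.
\item If $n\le n'\le n''$ coordinatewise and $n,n''\in\widetilde\Omega$, then $n'\in\widetilde\Omega$. Indeed, this holds for orthants and for their complements.
\item It is a disjoint union of at most $m$ boxes (products of three intervals), where $m$ does not depend on $\eps$. Each of its levels is finite.
\item For bounded $|n|$ and small $\eps$, its points project into the region where the weights are cubic.
\end{enumerate}

Only a bounded number of levels will be used. Let $\mathcal F_i$ be the space of functions on $\widetilde\Omega\cap\{|n|=\frac12-i\}$, extended by zero outside $\widetilde\Omega$. Write $\phi_k(n)$ for the value of $\phi_k$ at $\pi(n)$. It does not depend on $n_k$. Define $K:\mathcal F_i\to\mathcal F_{i+1}$ by
$$(Kf)(n)=\sum_k\phi_k(n)f(n+e_k),\qquad n\in\widetilde\Omega,$$
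and let $\mathcal H_i\subset\mathcal F_i$ be its kernel. For $i=0$ this is the invertible Kasteleyn matrix.

For a linear form $s$ on $\C^3$ put $s_k(n)=\langle s,P_k(\pi(n)_k)\rangle$. On a given level, $s_k$ depends only on $n_k$. Form the vectors $\boldsymbol\phi=(\phi_k(n))$, $\mathbf s=(s_k(n))$ and $\mathbf f=(f(n+e_k))$. By \eqref{eq_cubic}, $\boldsymbol\phi\cdot\mathbf s=0$.

\begin{lemma}\label{Lemma_D}
Let $f\in\mathcal F_i$, and assume that $\mathbf s=0$ on the support of $Kf$. Then the formula
\begin{equation}\label{eq_D}
(D_sf)(n)=\frac{s_{k+1}(n)f(n+e_{k+2})-s_{k+2}(n)f(n+e_{k+1})}{\phi_k(n)},\qquad n\in\widetilde\Omega,
\end{equation}
does not depend on $k$ and defines an element of $\mathcal H_{i+1}$. In particular, $D_s$ maps $\mathcal H_i$ to $\mathcal H_{i+1}$ for every $s$.
\end{lemma}

\begin{proof}
We have $\boldsymbol\phi\times(\mathbf s\times\mathbf f)=\mathbf s\,(Kf)(n)=0$. So $\mathbf s\times\mathbf f$ is proportional to $\boldsymbol\phi$, which is the first claim.

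Now let $n\in\widetilde\Omega$ lie one level lower. Then
\begin{multline*}
\phi_k(n)(D_sf)(n+e_k)\\
=s_{k+1}(n+e_k)f(n+e_k+e_{k+2})-s_{k+2}(n+e_k)f(n+e_k+e_{k+1}).
\end{multline*}
This is also true when $n+e_k\notin\widetilde\Omega$, since both sides then vanish by property 2. In the sum over $k$ the terms cancel in pairs.
\end{proof}

\begin{lemma}\label{Lemma_dim}
For each fixed $i$ and all small $\eps$, we have $\dim\mathcal H_i\le5mi$.
\end{lemma}

\begin{proof}
Let $\mathcal C_i$ be the kernel of $K^\top:\mathcal F_{i+1}\to\mathcal F_i$. Then
$$\dim\mathcal H_i=\dim\mathcal C_i+\dim\mathcal F_i-\dim\mathcal F_{i+1}.$$
Up to a shift and a reflection, the sizes of the levels of a box with sides $l_k\le\infty$ have the generating function $\prod_k(1-X^{l_k})/(1-X)^3$. Their second differences are thus at most $4$ in absolute value. Since $\dim\mathcal F_0=\dim\mathcal F_1$, we get $|\dim\mathcal F_i-\dim\mathcal F_{i+1}|\le4mi$.

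The operator $K^\top$ is obtained from $K$ by replacing $e_k$ with $-e_k$. The same replacement in Lemma \ref{Lemma_D} gives a map $D'_s:\mathcal C_{i+1}\to\mathcal C_i$. Choose $s$ so that none of the finitely many numbers $s_k(n)$ involved vanishes. If $D'_sg=0$, then for every $n\in\widetilde\Omega$ on the relevant level the three numbers $g(n-e_k)$ are either all zero or all nonzero.

If $n-e_k$ and $n-e_l$ lie in one box and $k\ne l$, then so does $n$. Each level of a box is connected by such moves. Hence $g$ is determined by its values at one point of each box. Thus $\dim\mathcal C_{i+1}\le\dim\mathcal C_i+m$. Since $\mathcal C_0=0$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{Th_polygon}}

Let $D_1,D_2,D_3$ be the operators $D_s$ for the three coordinate forms, and let $l=50m^2$. The ordered products $D_1^{i_1}D_2^{i_2}D_3^{i_3}$ with $i_1+i_2+i_3=l$ are linear maps from $\mathcal H_1$ to $\mathcal H_{l+1}$. There are $(l+1)(l+2)/2$ of them. By Lemma \ref{Lemma_dim}, the space of all such maps has dimension at most $25m^2(l+1)$, which is smaller. So there is a homogeneous polynomial $Q_\eps$ of degree $l$ with
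$$Q_\eps(D_1,D_2,D_3)\,\mathcal H_1=0.$$
Normalize its coefficients to have norm $1$, and pass to a subsequence along which $Q_\eps\to Q\ne0$. We show that this $Q$ works at every liquid point $\bx$.

Take a white triangle $w$ with $\eps w\to\bx$. Let $s$ be the linear form that vanishes on $P_1,P_2,P_3$ at $\pi(w)$, normalized there by $\phi_3\langle s,P_3'\rangle=1$. Differentiating \eqref{eq_cubic} along the plane $\sum\sx_k=0$, we find that $\phi_k\langle s,P_k'\rangle=1$ for all $k$. Therefore
$$s_k(w+n)=\eps n_k/\phi_k+o(\eps)\qquad\text{for }|n|=0.$$
The function $K\bigl(K^{-1}(\cdot,w)\bigr)$ is supported at $w$, where $\mathbf s=0$. By Lemma \ref{Lemma_D},
$$f=\eps^{-1}D_sK^{-1}(\cdot,w)\in\mathcal H_1.$$
Use \eqref{eq_D} with $k=3$. Lemmas \ref{Lemma_Kinv} and \ref{Lemma_CD} give
$$f(w+n)\to\frac{E_+(n)-E_-(n)}{2\pi i\,\phi_1\phi_2\phi_3},\qquad|n|=0.$$

Near $w$ the operators $D_j$ converge to difference operators with constant coefficients. By \eqref{eq_D}, the limit of $D_j$ multiplies $E_\pm$ by the $j$th coordinate of the vector
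$$\frac{a_2}{\phi_1\phi_2\phi_3}\Bigl(\phi_1P_1-\frac{a_1\zeta_0^{\pm1}}{a_2}\,\phi_2P_2\Bigr).$$
The expression in parentheses is $M_\bx(\bar z)$ for $E_+$ and $M_\bx(z)$ for $E_-$. Passing to the limit in $Q_\eps(D_1,D_2,D_3)f=0$, we obtain
$$Q(M_\bx(\bar z))\,E_+(n)=Q(M_\bx(z))\,E_-(n)\qquad\text{for all }n\in\Z^3\text{ with }|n|=-l.$$
Since $\zeta_0$ is not real, $E_+$ and $E_-$ are linearly independent on this level. Hence $Q(M_\bx(z))=0$. \qed

\begin{Remark}
The degree $50m^2$ is far from optimal. For a polygon with $3d$ sides in cyclically repeating directions, the results of \cite{KO} suggest degree $d$. We have proved this only for the elliptic hexagon.
\end{Remark}

\section{Appendix. Counting height functions}

We use two standard descriptions of the entropy, see \cite{CKP}, \cite{KOS}, \cite{Sh}, \cite{Go2}. First, for $p\in\operatorname{int}\Delta$ the number $\Ent(p)$ is the entropy of $\mu(p)$ per vertex. Second, for all $p\in\Delta$,
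\begin{equation}\label{eq_Legendre}
\Ent(p)=\inf_{a}\Bigl(\mathcal R(a)-\sum_kp_k\log a_k\Bigr),
\end{equation}
where $\mathcal R(a)$ is the average of $\log|\sum a_k\zeta_k|$ over the unit torus. All constants below are absolute.

\begin{lemma}\label{Lemma_upper}
Fix boundary values on $[0,m]^2$, and let $p$ be the mean gradient that they determine. The number of height functions with these boundary values is at most $\exp(m^2\Ent(p)+Cm^{3/2})$.
\end{lemma}

\begin{proof}
Denote this number by $Z$. The boundary values determine the lozenges that stick out of the square. The remaining lozenges tile a domain without holes, and at most $m^2p_k$ of them have type $k$. Take positive weights $a_k$ with $\max a_k=1$. By Kasteleyn's theorem,
$$Z\prod_ka_k^{m^2p_k}\le|\det K|,$$
where $K$ is the weighted adjacency matrix of that domain.

The matrix $K$ is obtained from the matrix of the $(m+1)\times(m+1)$ torus by deleting $O(m)$ rows and columns. The singular values of the torus matrix are $|a_1\zeta_1+a_2\zeta_2+a_3|$, where $\zeta_1^{m+1}=\zeta_2^{m+1}=1$. A minor of size $j$ is bounded by the product of the $j$ largest singular values. So for $\delta=m^{-1/2}$,
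$$\log|\det K|\le\sum_{\zeta_1,\zeta_2}\log\max\bigl(|a_1\zeta_1+a_2\zeta_2+a_3|,\delta\bigr)+Cm\log(1/\delta).$$
The summand is $C/\delta$-Lipschitz, so replacing the sum by an integral costs $O(m/\delta)$. Removing the truncation changes the average by $O(\delta)$, as one sees by integrating first in a variable $\zeta_k$ with $a_k=1$. Thus $\log|\det K|\le m^2\mathcal R(a)+Cm^{3/2}$. Now apply \eqref{eq_Legendre}.
\end{proof}

\begin{lemma}\label{Lemma_lower}
Let $\ell$ be a linear function with gradient $p\in\operatorname{int}\Delta$. The number of height functions on $[0,m]^2$ with $H(0)=0$ and $|H-\ell|\le Cm^{4/5}$ is at least $\exp(m^2\Ent(p)-Cm^{9/5})$.
\end{lemma}

\begin{proof}
Sample $H$ from $\mu(p)$, with $H(0)=0$. The increments of $H$ along a lattice line are described by a determinantal process with a Hermitian kernel; for vertical lines this is \eqref{eq_G} with $n_3=1$. So they are negatively correlated. On the square, therefore, $H(v)$ has mean $\ell(v)$ and variance $O(m)$.

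Apply Chebyshev's inequality at the $O(m^{2/5})$ points of a grid of mesh $m^{4/5}$, and use the Lipschitz property. We find that $|H-\ell|\le Cm^{4/5}$ on the whole square, except with probability $O(m^{-1/5})$.

Let $Z$ be the number in the statement. There are at most $e^{Cm^2}$ height functions with $H(0)=0$ in total. Hence the entropy of the restriction of $H$ to the square is at most $\log2+\log Z+Cm^{9/5}$. By subadditivity, this entropy is at least $m^2\Ent(p)$.
\end{proof}

\end{document}
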